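\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[ruled,vlined,linesnumbered]{algorithm2e}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\APS}{\operatorname{APS}}
\SetKwInOut{Input}{Input}
\SetKwInOut{Output}{Output}

\title{A constant fraction of the anyprice share for subadditive valuations and arbitrary entitlements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \emph{fair allocation with arbitrary entitlements}, a set $U$ of $m$ indivisible items is divided among $n$ agents. Agent $i$ has a valuation $v_i:2^U\to\R_+$ and an entitlement $b_i>0$, and the entitlements sum to $1$. Her \emph{anyprice share} (APS) is the value that she can buy with budget $b_i$ when an adversary sets item prices that sum to $1$. The goal is to give every agent a large fraction of her APS.

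A constant fraction is known to be achievable for additive, submodular and XOS valuations. For \emph{subadditive} valuations, Feige and Grinberg obtained a fraction $(1-o(1))\log\log m/\log m$, which left open whether a constant is possible.

We show that it is: \emph{for subadditive valuations and arbitrary entitlements, there is always an allocation that gives every agent a constant fraction of her APS.}

The proof uses an idea from the budget-feasible mechanism of Neogi, Pashkovich and Swamy. A valuable set either contains a valuable random subset with small marginals, or has dual prices that protect it against sparse deletions. We serve agents with sets of the first kind by a single round of random bids. Agents of the second kind bid again whenever they are outbid, and the dual prices protect each of them from the chain reaction that her own bids set off.
\end{abstract}

\section{Introduction}

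In \emph{fair allocation with arbitrary entitlements}, we have a set $U$ of $m$ indivisible items and $n$ agents. Agent $i$ has a monotone valuation $v_i:2^U\to\R_+$ and an entitlement $b_i>0$, where $\sum_i b_i=1$. The agents may be, for instance, heirs or partners with unequal stakes. An \emph{allocation} is a tuple $(A_1,\dots,A_n)$ of disjoint subsets of $U$, and there are no payments.

Babaioff, Ezra and Feige~\cite{BEF} proposed to measure what agent $i$ is owed by her \emph{anyprice share},
\[
\APS_i:=\min_{p\in\R_+^U:\ p(U)=1}\ \max\{v_i(S): p(S)\le b_i\},
\]
where $p(S)=\sum_{e\in S}p_e$. An allocation is \emph{$\gamma$-APS} if $v_i(A_i)\ge\gamma\cdot\APS_i$ for every $i$. A basic question is which classes of valuations admit a constant $\gamma>0$. This is known for additive~\cite{BEF}, submodular~\cite{BF} and XOS~\cite{FG} valuations.

The remaining class in this hierarchy is that of subadditive valuations. For these, Feige and Grinberg~\cite{FG} showed that $\gamma=(1-o(1))\log\log m/\log m$ is achievable. To our knowledge, this is the best previous bound for arbitrary entitlements.

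\subsection{Our contributions}

\emph{We prove that subadditive valuations admit a constant $\gamma$, whatever the entitlements are.}

\begin{theorem}\label{thm:main}
Every instance with subadditive valuations and arbitrary entitlements has a $2^{-25}$-APS allocation.
\end{theorem}

No fraction above $1/2$ can be guaranteed, even with equal entitlements~\cite{GHSSY}, so the best possible fraction is $\Theta(1)$. We have not optimized the constant. The proof uses fixed-point theorems, and we make no claim about running time. The guarantee carries over to every share that the APS dominates~\cite{BEF}. These include the $\ell$-out-of-$d$ maximin share for $\ell/d\le b_i$, and hence the usual maximin share when all entitlements are equal.

By LP duality, $\APS_i\ge1$ means that there is a distribution over sets of value at least $1$ in which every item appears with probability at most $b_i$. Such bounded-marginal distributions drive the budget-feasible mechanism of Neogi, Pashkovich and Swamy~\cite{NPS}, who build on D\"utting, Kesselheim and Lucier~\cite{DKL}. Their idea is to sample a set $S$ and then solve a second bounded-marginal LP inside $S$. If this LP has a large value, the two distributions compose into one with much smaller marginals. If it has a small value, its dual prices certify that deleting a cheap subset of $S$ does little harm. They search through $O(\log\log m)$ marginal bounds to make the second case occur, and lose that factor.

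We apply this alternative once per agent, with a marginal bound of about $b_i^{1/5}$, and make use of both cases. This yields our main technical result.

\begin{theorem}[Informal version of Theorem~\ref{thm:multi}]\label{thm:informal}
Suppose that each subadditive agent $i$ has a distribution over sets of value at least $1$ with marginals at most $b_i$, and that $\sum_i b_i$ is a small enough constant. Then we can give every agent a set of value at least $1/6$ so that no item is used more than $7$ times.
\end{theorem}

A lemma of Feige~\cite{Fei25} removes bounded overlaps, but charges each agent the value of one of her items. With equal entitlements this is harmless, since an agent who values a single item highly can be removed together with that item. With unequal entitlements, many small agents removed in this way may ruin a large one. So passing from Theorem~\ref{thm:informal} to Theorem~\ref{thm:main} takes a further argument.

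\subsection{Technical overview}

Suppose that an agent wants a set $S$ and faces a random vector $\tau$ of opposing bids. If she bids just above an independent copy of $\tau$, then by symmetry and subadditivity she wins half the value of $S$ with probability at least $1/2$. If she bids above the maximum of $M$ copies, she fails with probability at most $1/(M+1)$. A fixed-point theorem lets all agents do this at once, provided that the bids do not escalate without bound.

We need \emph{every} agent to succeed. A union bound calls for about $1/b_i$ copies for agent $i$. If items may be shared by six agents, we can afford this when $\sum_i b_i^{5/6}$ is bounded (Lemma~\ref{lem:oneshot}). This covers all agents who can reduce their marginals from $b_i$ to about $b_i^{6/5}$. It also covers any random group of agents to which each agent $i$ belongs with probability $O(b_i^{1/5})$. It therefore suffices to serve each remaining agent with probability about $1-b_i^{1/5}$.

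This is where unequal entitlements hurt. The choices of a few large agents can defeat a tiny agent with a probability far above what she can tolerate. Treating each order of magnitude separately would cost an unbounded factor.

\paragraph{Bidding again.}
We let an agent who loses draw new sets and bid again, with all her earlier bids remaining in force. She bids against stronger and stronger parts of the distribution of $\tau$, ranked by a median order. If $\tau$ were independent of her own bids, she would need an $s$-th attempt with probability $O(2^{-s})$, and the bids would stay bounded.

But $\tau$ is not independent of her bids. They can make other agents bid again, and those agents may in turn outbid her. We show that this chain reaction is usually small. The process is monotone, so by Russo's formula a weighted sum of the sizes of all chain reactions is the derivative of the total load, which we can bound. Moreover, the chain reaction consists of freshly sampled sets, and so it has small marginals. An agent who cannot reduce her marginals has dual prices, and they protect her against exactly this kind of deletion.

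\paragraph{Constructing the allocation.}
Agents who value many single items highly first reserve two such items each, when they can. The other agents use Theorem~\ref{thm:informal} on sets that contain few reserved items. Some agents may then be left without any valuable item. We show that, conditioned on avoiding the items that are gone, their distributions still have bounded total marginals, so that Theorem~\ref{thm:informal} applies a second time. Feige's lemma then removes all overlaps.

\subsection{Related work}

Most work on subadditive valuations concerns equal entitlements and the maximin share (MMS) of Budish~\cite{Bud}. Ghodsi et al.~\cite{GHSSY} obtained a fraction $\Omega(1/\log m)$. Later work reached $\Omega(1/\log n)$~\cite{FH}, $\Omega(1/(\log\log n)^2)$~\cite{SS} and $\Omega(1/\log\log n)$~\cite{Fei25}. See~\cite{Fei26,LS} for more recent developments.

Bidding a copy of the opposing bids is due to Feldman, Fu, Gravin and Lucier~\cite{FFGL} and to Bei, Chen, Gravin and Lu~\cite{BCGL}, and it underlies the item-bidding game of~\cite{NPS}. Correa and Cristi~\cite{CC} combined it with a fixed-point argument to prove a prophet inequality. MacRury et al.~\cite{MNPSSS} used a fixed point over integer bids to reprove a lemma of~\cite{SS} that satisfies most agents, and our Lemma~\ref{lem:oneshot} is a variant of these arguments. Repeated bidding resembles the resampling of Moser and Tardos~\cite{MT}, except that nothing is ever withdrawn. Median orders come from the theory of tournaments~\cite{HT}.

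\subsection*{Future directions}
The best constant remains to be determined. We also do not know whether a constant fraction of the APS can be achieved in polynomial time with demand queries.

\section{Preliminaries}

All valuations are normalized ($v(\emptyset)=0$), monotone and subadditive ($v(S\cup T)\le v(S)+v(T)$). We write $v(e)$ for $v(\{e\})$ and $S-e$ for $S\setminus\{e\}$.

\paragraph{Distributions with bounded marginals.}
A \emph{$(z,b)$-lottery} for $v$ is a distribution over sets $S$ with $v(S)\ge z$ such that $\Pr[e\in S]\le b$ for all $e\in U$. The share $\APS_i$ equals the largest $z$ for which $v_i$ has a $(z,b_i)$-lottery~\cite{BEF}. Conditioning a $(z,b)$-lottery on an event of probability at least $q$ gives a $(z,b/q)$-lottery. A set \emph{lies under} a lottery if it is contained in some set of the support.

\paragraph{Multi-allocations.}
A tuple of sets $(A_i)$ has \emph{multiplicity} at most $d$ if each item belongs to at most $d$ of the sets. The next two lemmas are known in essence, and we prove them in Appendix~\ref{app} in the form that we need.

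\begin{lemma}[\cite{Fei25}]\label{lem:halve}
If $(A_i)$ has multiplicity at most $d$, then there are sets $A_i'\subseteq A_i$ of multiplicity at most $\lceil d/2\rceil$ such that $v_i(A_i')\ge\frac12\min_{e\in A_i}v_i(A_i-e)$ whenever $A_i\ne\emptyset$.
\end{lemma}

\paragraph{Median orders.}
Let $\mu$ be a distribution on a finite set $\Theta$. Let $B:\Theta^2\to[0,1]$ satisfy $B(\theta,\tau)+B(\tau,\theta)\ge1$ for all $\theta,\tau$. A linear order $o$ of $\Theta$ is a \emph{median order} for $(\mu,B)$ if it maximizes
\[
\sum_{\theta\text{ before }\tau}\mu(\theta)\mu(\tau)B(\theta,\tau).
\]
Given any order $o$, cut $(0,1]$ into consecutive half-open intervals of lengths $\mu(\theta)$, following $o$. Let $\theta^o(y)$ be the element whose interval contains $y$. For uniform $y$, the element $\theta^o(y)$ has law $\mu$.

\begin{lemma}\label{lem:median}
If $o$ is a median order and $0\le z<u\le1$, then $\int_z^uB(\theta^o(y),\theta^o(u))\,dy\ge(u-z)/2$.
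\end{lemma}

\section{Finding a good multi-allocation}

This section proves the following precise form of Theorem~\ref{thm:informal}.

\begin{theorem}\label{thm:multi}
Let $z>0$. Suppose that each agent $k$ has a $(z,b_k)$-lottery, where $b_k>0$ and $\sum_kb_k\le2^{-9}$. Then there are sets $(A_k)$ of multiplicity at most $7$ such that each $A_k$ lies under the lottery of $k$ and satisfies $v_k(A_k)\ge z/6$.
\end{theorem}

By scaling, we take $z=1$ throughout the section. We start with the alternative that we take from~\cite{NPS}. Call a set $S$ \emph{$\kappa$-robust} for $v$ if there is a price vector $p^S\in\R_+^S$ with
\[
p^S(S)\le1/\kappa,\qquad p^S(T)\ge1\ \text{ for every }T\subseteq S\text{ with }v(T)\ge1/3.
\]

\begin{lemma}\label{lem:dual}
If $S$ is not $\kappa$-robust for $v$, then $v$ has a $(1/3,\kappa)$-lottery supported on subsets of $S$.
\end{lemma}

\begin{proof}
Take a variable $x_T\ge0$ for each $T\subseteq S$ with $v(T)\ge1/3$. Maximize $\sum_Tx_T$ subject to $\sum_{T\ni e}x_T\le\kappa$ for all $e\in S$. The dual minimizes $\kappa p(S)$ subject to $p\ge0$ and $p(T)\ge1$ for all these sets $T$. Since $S$ is not $\kappa$-robust, the optimum exceeds $1$. Scale an optimal $x$ down to total mass $1$.
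\end{proof}

The next two lemmas handle the two sides of this alternative. Their proofs use the following terms. Fix a large integer $L$, and let $\Theta=\{0,\dots,L\}^U$. A \emph{claim} is a pair $(S,\theta)$ with $S\subseteq U$ and $\theta\in\Theta$. It \emph{bids} $\theta_e+1$ on each $e\in S$ and $0$ on other items. Against a threshold vector $\tau\in\Theta$, it \emph{wins} the items on which it bids more than the threshold, namely $\{e\in S:\theta_e\ge\tau_e\}$. A claim of agent $k$ \emph{beats} $\tau$ if this set has $v_k$-value at least $1/2$.

\begin{lemma}\label{lem:oneshot}
Suppose that each agent $k$ has a $(z_k,a_k)$-lottery $\D_k$ with $z_k>0$, where $\sum_ka_k\le1/2$ and $\sum_ka_k^{5/6}\le2$. Then there are sets $(A_k)$ of multiplicity at most $6$ such that $A_k$ lies under $\D_k$ and $v_k(A_k)\ge z_k/2$.
\end{lemma}

\begin{proof}
Scale each valuation so that $z_k=1$, and let $M_k=\lfloor1/a_k\rfloor$. Given distributions $(\mu_k)$ on $\Theta$, each agent $k$ independently draws $S_k\sim\D_k$ and $\theta^1,\dots,\theta^{M_k}\sim\mu_k$. She makes the claim $(S_k,\max_g\theta^g)$, where the maximum is taken coordinatewise. Let $\tau_{k,e}$ be the minimum of $L$ and the sixth-highest bid of the other agents on $e$, with missing bids counted as $0$. The law of $\tau_k$ is a continuous function of $(\mu_i)$. By Brouwer's theorem, we may therefore assume that $\tau_k\sim\mu_k$ for all $k$. Let $A_k$ be the set that the claim of $k$ wins against $\tau_k$.

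Fix $k$ and put $\theta^0=\tau_k$. The vectors $\theta^0,\dots,\theta^{M_k}$ are i.i.d.\ and independent of $S_k$. Define
\[
G_g=\{e\in S_k:\theta^g_e\le\max_{h\ne g}\theta^h_e\},\qquad g=0,\dots,M_k.
\]
Any two of these sets cover $S_k$, so at most one has value below $1/2$. Since $A_k=G_0$, symmetry gives $\Pr[v_k(A_k)<1/2]\le1/(M_k+1)\le a_k$.

Let $\pi_\ell=\max_{k,e}\Pr[\tau_{k,e}\ge\ell]$. Agent $i$ bids at least $\ell+1$ on a given item with probability at most $a_i\min\{1,M_i\pi_\ell\}\le a_i^{5/6}\pi_\ell^{1/6}$. The agents bid independently, so
\[
\pi_{\ell+1}\le\frac1{6!}\Bigl(\sum_ia_i^{5/6}\Bigr)^6\pi_\ell\le\frac{\pi_\ell}2.
\]
If seven agents win $e$, then the lowest bidder $k$ among them has $\tau_{k,e}=L$. Hence the conclusion fails with probability at most $\sum_ka_k+nm2^{-L}$, where $n$ is the number of agents. This is less than $1$ for large $L$.
\end{proof}

\begin{lemma}\label{lem:retry}
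Suppose that $\sum_ka_k\le2^{-8}$, and let $\kappa_k=(256a_k)^{1/5}\le1$. Suppose that each agent $k$ has a $(1,a_k)$-lottery $\D_k$ supported on $\kappa_k$-robust sets. Then there is a set $F$ of agents with $\sum_{k\in F}a_k^{4/5}\le1/4$, and there are disjoint sets $(A_k)_{k\notin F}$, such that $A_k$ lies under $\D_k$ and $v_k(A_k)\ge1/6$.
\end{lemma}

We prove this lemma at the end of the section, after deriving the theorem from it.

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Let $a_k=2b_k$ and $\kappa_k=(256a_k)^{1/5}$. Call agent $k$ \emph{robust} if her lottery yields a $\kappa_k$-robust set with probability at least $1/2$. Conditioning on this event gives a $(1,a_k)$-lottery. Apply Lemma~\ref{lem:retry} to the robust agents, and let $F$ be the exceptional set.

For any other agent $k$, draw $S$ conditioned on not being $\kappa_k$-robust, and then draw a subset of $S$ using Lemma~\ref{lem:dual}. This is a $(1/3,a_k\kappa_k)$-lottery, and $(a_k\kappa_k)^{5/6}=256^{1/6}a_k\le3a_k$. For these agents together with those in $F$, the marginal bounds sum to at most $2^{-8}$, and their $5/6$-th powers sum to at most $3\cdot2^{-8}+1/4$. So Lemma~\ref{lem:oneshot} gives each of them a set of value at least $1/6$. The total multiplicity is at most $1+6$.
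\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:retry}]
Let $h_k=\lfloor\log_2(1/\kappa_k)\rfloor$, so that $\kappa_k\le2^{-h_k}<2\kappa_k$. For $r\ge1$, let $I_r=(2^{-r-1},2^{-r+1}]$. This interval has length $\frac32\cdot2^{-r}$, and each point lies in at most two such intervals. Define
\[
B_k(\theta,\tau)=\Pr_{S\sim\D_k}[(S,\theta)\text{ beats }\tau].
\]
Subadditivity gives $B_k(\theta,\tau)+B_k(\tau,\theta)\ge1$.

\medskip\noindent\textbf{The process.}
For each agent $k$, the process takes as parameters a distribution $\mu_k$ on $\Theta$ and a distribution $\sigma_k$ on linear orders of $\Theta$.
\begin{enumerate}
\item Each agent $k$ independently draws an order $o_k\sim\sigma_k$ and prepares $h_k$ \emph{batches} of claims. Batch $s$ contains eight claims of each \emph{type} $r=1,\dots,s$. A claim of type $r$ is $(S,\theta^{o_k}(y))$, where $S\sim\D_k$, the number $y$ is uniform in $I_r$, and $\theta^{o_k}$ is defined using $\mu_k$. All draws of $S$ and $y$ are independent.
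\item Independently of step 1, draw $t$ uniformly from $[0,1]$. Given $t$, each agent $k$ independently receives a \emph{mode}. She is \emph{forced} with probability $\kappa_kt$, \emph{absent} with probability $\kappa_k(1-t)$, and \emph{ordinary} otherwise.
\item A \emph{state} is a vector $x$ with $x_k\in\{0,\dots,h_k\}$. In state $x$, the claims in the first $x_k$ batches of agent $k$ are \emph{active}. Let $\tau_k(x)_e$ be the minimum of $L$ and the highest bid on $e$ by an active claim of another agent, or $0$ if there is no such claim. Agent $k$ is \emph{content} at $x$ if one of her active claims wins a set of value at least $1/6$ against $\tau_k(x)$.

Start with $x_k=h_k$ for forced agents and $x_k=0$ for the others. As long as some ordinary agent $k$ with $x_k<h_k$ is not content, increase $x_k$ by one for the least such $k$. Let $X$ be the final state.
\end{enumerate}
Let $X^{k,0}$ and $X^{k,1}$ be the final states when the mode of $k$ is changed to absent and to forced, respectively, with all other random choices unchanged. We use two properties of the process.

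The first is \emph{monotonicity}: $X^{k,0}\le X\le X^{k,1}$ coordinatewise. To see this, fix the modes. Let $x'$ be a state that dominates the initial state, and in which each ordinary agent $i$ is content or has $x'_i=h_i$. Then the run never exceeds $x'$. Indeed, if $x\le x'$ and $x_i=x'_i<h_i$ for an ordinary $i$, then $\tau_i(x)\le\tau_i(x')$, so $i$ is content at $x$. Now take $x'=X$ for the run in which $k$ is absent, and $x'=X^{k,1}$ for the actual run.

The second is \emph{freshness}: whether a given batch is ever activated, in any one of these runs, does not depend on the claims in that batch. This holds because a run does not look at a batch before activating it.

\medskip\noindent\textbf{The fixed point.}
Let $\tau_k^0=\tau_k(X^{k,0})$. This vector is independent of the order and the claims of agent $k$. Its law is continuous in $(\mu_i,\sigma_i)_i$, because for each order $o$ the law of $\theta^o(y)$, with $y$ uniform in $I_r$, is continuous in $\mu_i$. The distributions supported on median orders for $(\mu_k,B_k)$ form a nonempty convex set, and this correspondence has a closed graph. By Kakutani's theorem, we can choose the parameters so that, for every $k$,
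\[
\tau_k^0\sim\mu_k,\qquad\text{and}\qquad o_k\text{ is a median order for }(\mu_k,B_k)\text{ almost surely.}
\]

\medskip\noindent\textbf{The number of batches.}
Fix $k$ and condition on $o_k$. We may write $\tau_k^0=\theta^{o_k}(u)$, where $u$ is uniform and independent of the claims of $k$. Suppose that $u\in(2^{-r},2^{-r+1}]$. By Lemma~\ref{lem:median} with $z=2^{-r-1}$, each claim of type $r$ beats $\tau_k^0$ with probability at least $2^{-r-2}/|I_r|=1/6$, independently of the others. Since $(5/6)^8\le1/4$, for $0\le s\le h_k$ we have
\begin{equation}\label{eq:beat}
\Pr[\text{no claim in batches }1,\dots,s\text{ beats }\tau_k^0\mid o_k]
\le2^{-s}+\sum_{r=1}^s2^{-r}4^{-(s-r+1)}\le\tfrac32\cdot2^{-s}.
\end{equation}

Let $C_k$ be the union of the sets in the claims of other agents that are active in $X^{k,1}$ but not in $X^{k,0}$. This is the chain reaction of $k$. Let $E_k$ be the event that $v_k(S\cap C_k)\ge1/3$ for some claim $(S,\theta)$ prepared by $k$.

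By monotonicity, every state $x$ of the actual run satisfies $\tau_k(x)_e\le\tau^0_{k,e}$ for all $e\notin C_k$. So if $E_k$ does not occur, a claim that beats $\tau_k^0$ wins value at least $1/2-1/3=1/6$ in every such state. Once that claim is active, $k$ stays content. Define
\[
c_k(o_k)=4+\frac{\Pr[E_k\mid o_k]}{\kappa_k},\qquad c_k=\Ex[c_k(o_k)],\qquad\Gamma=\sum_ka_kc_k.
\]
Agent $k$ is ordinary with probability $1-\kappa_k$. Hence \eqref{eq:beat} gives
\begin{align}
\Pr[X_k\ge s\mid o_k]&\le\kappa_k+3\cdot2^{-s}+\Pr[E_k\mid o_k]\le c_k(o_k)\,2^{-s}\qquad(1\le s\le h_k),\label{eq:tail}\\
\Pr[k\text{ is not content at }X]&\le\kappa_k+\tfrac32\cdot2^{-h_k}+\Pr[E_k]\le\kappa_kc_k.\label{eq:fail}
\end{align}

\medskip\noindent\textbf{Chain reactions are small.}
We show that $\Gamma\le1/32$. Define the \emph{load} of a state by $W(x)=\sum_ia_i\sum_{s\le x_i}8s$. By \eqref{eq:tail},
\begin{equation}\label{eq:load}
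\Ex[W(X)]\le\Gamma\sum_{s\ge1}8s2^{-s}=16\Gamma.
\end{equation}
Let $\Delta_k=W(X^{k,1})-W(X^{k,0})\ge0$ and $w(t)=\Ex[W(X)\mid t]$. The modes are independent given $t$, so differentiating the product measure, as in Russo's formula~\cite{Rus}, gives $w'(t)=\sum_k\kappa_k\Ex[\Delta_k\mid t]$. Integrating by parts and using \eqref{eq:load}, we obtain
\begin{equation}\label{eq:russo}
\sum_k\kappa_k\Ex[(1-t)\Delta_k]=\int_0^1(1-t)w'(t)\,dt=\Ex[W(X)]-w(0)\le16\Gamma.
\end{equation}

We now use the dual prices. Agent $k$ prepares $4h_k(h_k+1)\le6\cdot2^{h_k}\le6/\kappa_k$ claims. Let $P\in\R_+^U$ be the sum of the price vectors $p^S$ of their sets, extended by zeros. Then $P(U)\le6/\kappa_k^2$, and $E_k$ implies $P(C_k)\ge1$.

Consider batch $s$ of an agent $i\ne k$, and condition on all random choices except the claims in this batch. This determines $t$ and $P$. By freshness, it also determines whether $X^{k,0}_i<s\le X^{k,1}_i$. Each of the $8s$ sets in the batch has conditional expected $P$-price at most $a_iP(U)$. Summing over batches and applying Markov's inequality gives
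\[
\Pr[E_k\mid t]\le\Ex[P(C_k)\mid t]\le6\kappa_k^{-2}\,\Ex[\Delta_k\mid t].
\]
We use this bound when $1-t\ge\kappa_k$, and the trivial bound otherwise. Thus
\[
\Pr[E_k]\le\kappa_k+6\kappa_k^{-3}\,\Ex[(1-t)\Delta_k].
\]
Since $a_k=\kappa_k^5/256$, it follows from \eqref{eq:russo} that
\[
\Gamma\le5\sum_ka_k+\frac6{256}\sum_k\kappa_k\Ex[(1-t)\Delta_k]\le\frac5{256}+\frac38\,\Gamma.
\]
As $\Gamma$ is finite, this gives $\Gamma\le1/32$.

\medskip\noindent\textbf{The bids stay bounded.}
Let $\pi_\ell=\max_{k,e}\Pr_{\theta\sim\mu_k}[\theta_e\ge\ell]$. Fix an item $e$, a level $\ell\le L$ and an agent $i$, and condition on $o_i$. The set $Y=\{y:\theta^{o_i}(y)_e\ge\ell\}$ has length at most $\pi_\ell$. A claim of type $r$ bids at least $\ell+1$ on $e$ with probability at most $a_i|Y\cap I_r|/|I_r|$. By freshness and \eqref{eq:tail}, the expected number of claims of $i$ that are active in $X$ and make such a bid is at most
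\[
\sum_{s\ge1}c_i(o_i)2^{-s}\sum_{r\le s}8a_i\frac{|Y\cap I_r|}{|I_r|}
=\frac{32}3a_ic_i(o_i)\sum_r|Y\cap I_r|\le\frac{64}3a_ic_i(o_i)\pi_\ell.
\]
Summing over agents, we obtain
\begin{equation}\label{eq:bids}
\Pr[\text{a claim active in }X\text{ bids at least }\ell+1\text{ on }e]\le\tfrac{64}3\Gamma\pi_\ell\le\tfrac23\pi_\ell.
\end{equation}
Since $\tau_k^0\sim\mu_k$ and $X^{k,0}\le X$, this implies $\pi_{\ell+1}\le\frac23\pi_\ell$. So $\pi_L\le(2/3)^L$.

\medskip\noindent\textbf{Conclusion.}
Let $F$ be the set of agents who are not content at $X$. Give every other agent a set of value at least $1/6$ that one of her active claims wins at $X$. If two agents win the same item, then both must bid $L+1$ on it. By \eqref{eq:bids}, the sets are therefore disjoint except with probability at most $m(2/3)^L$, which is below $1/2$ for large $L$.

By \eqref{eq:fail}, $\Ex[\sum_{k\in F}a_k/\kappa_k]\le\Gamma\le1/32$. So with positive probability the sets are disjoint and $\sum_{k\in F}a_k/\kappa_k\le1/16$. In that case
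\[
\sum_{k\in F}a_k^{4/5}=256^{1/5}\sum_{k\in F}a_k/\kappa_k\le1/4.\qedhere
\]
\end{proof}

\section{The fair allocation}

We now derive Theorem~\ref{thm:main} from Theorem~\ref{thm:multi}. Discard agents whose APS is zero, and scale the remaining valuations so that $\APS_i=1$. Then $\sum_ib_i\le1$, and agent $i$ has a $(1,b_i)$-lottery $\D_i$. Number the agents so that $b_1\ge b_2\ge\dots\ge b_n$, which gives $ib_i\le1$. Set
\[
K=2^{14},\qquad z=2^{-16},\qquad\gamma=2^{-25}.
\]

Let $H_i=\{e:v_i(e)\ge\gamma\}$ be the set of items that are \emph{large} for $i$. Any one of them satisfies her. Agent $i$ is \emph{rich} if $b_i|H_i|>7/8$, and \emph{poor} otherwise. Algorithm~\ref{alg} describes the construction. Lemmas~\ref{lem:poor} and~\ref{lem:stranded} supply the sets that it uses, and Lemma~\ref{lem:final} proves the guarantee.

\begin{algorithm}[ht]
\caption{Constructing a $\gamma$-APS allocation}\label{alg}
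\Input{Valuations $v_i$ with $\APS_i=1$, and entitlements $b_1\ge\dots\ge b_n$}
\Output{An allocation}
In order of index, each rich agent $i$ \emph{reserves} two items of $H_i$ that are not yet reserved. If fewer than two remain, she reserves all that remain and is called \emph{critical}. Let $Z_i$ be the set of items reserved by agents $1,\dots,i$. Let $i^*$ be the largest critical index, or $0$ if there is none.

Give each poor agent $k$ a set $T_k$ using Lemma~\ref{lem:poor}. Let $T$ be the union of these sets.

In order of index, each rich agent $i\le i^*$ \emph{takes} one item of $(H_i\cap Z_i)\setminus T$ that is not yet taken, if there is one. Let $Q$ be the set of taken items. A rich agent of any index who has taken nothing is \emph{stranded} if she is critical, and \emph{paired} otherwise.\label{step:take}

Give each stranded agent a set using Lemma~\ref{lem:stranded}.

Apply Lemma~\ref{lem:halve} four times to the sets of the poor and stranded agents.

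Give each paired agent her two reserved items. Apply Lemma~\ref{lem:halve} once to the sets of the poor, stranded and paired agents.

\Return the resulting sets, together with the items taken in step~\ref{step:take}.
\end{algorithm}

We first note that, when no item is large, value can be traded for smaller marginals.

\begin{lemma}\label{lem:split}
Suppose that agent $k$ has a $(1/2,b)$-lottery whose sets avoid $H_k$. Then she has a $(z,b/K)$-lottery whose sets lie under it.
\end{lemma}

\begin{proof}
From a set in the support, repeatedly remove an inclusion-minimal subset of value at least $z$. Each such subset has value below $z+\gamma$, and $K(z+\gamma)\le1/2$. By subadditivity, we obtain $K$ disjoint subsets of value at least $z$. Choose one of them uniformly.
\end{proof}

\begin{lemma}\label{lem:poor}
The poor agents can be given sets $(T_k)$ of multiplicity at most $7$ such that $v_k(T_k)\ge z/6$, $T_k\cap(H_k\cup Z_k)=\emptyset$, and $b_i|T_k\cap Z_i|\le b_k$ for every critical $i$.
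\end{lemma}

\begin{proof}
Let $\Lambda$ be the set of integers $\ell\ge0$ for which $[2^\ell,2^{\ell+1})$ contains a critical index, and let $i_\ell$ be the largest such index. A critical agent $i$ has $H_i\subseteq Z_i$, and $|Z_i|\le2i$. So
\begin{equation}\label{eq:critical}
ib_i>7/16\qquad\text{for every critical }i.
\end{equation}
Hence $2^\ell b_{2^\ell}>7/32$ for each $\ell\in\Lambda$. Since the entitlements are sorted, $\sum_\ell2^\ell b_{2^\ell}\le2\sum_ib_i\le2$. Therefore $|\Lambda|\le9$.

Define the additive function $\omega(S)=\sum_{\ell\in\Lambda}2^{-\ell}|S\cap Z_{i_\ell}|$. Then $\omega(U)\le36$. For a critical index $i\in[2^\ell,2^{\ell+1})$, we have $b_i\le2^{-\ell}$, and so $b_i|S\cap Z_i|\le\omega(S)$.

Fix a poor agent $k$ and draw $S\sim\D_k$. We have $\Pr[S\cap H_k=\emptyset]\ge1/8$ and $\Ex|S\cap Z_k|\le2kb_k\le2$. So with probability at least $1/16$, the set $S$ avoids $H_k$ and has fewer than $32$ items in $Z_k$. Condition on this event and delete the items of $Z_k$. The remaining value is at least $1-32\gamma\ge1/2$.

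Lemma~\ref{lem:split} now gives a $(z,16b_k/K)$-lottery, under which $\Ex[\omega(S)]\le576b_k/K\le b_k/2$. Conditioning on $\omega(S)\le b_k$ gives a $(z,32b_k/K)$-lottery. Since $32/K=2^{-9}$, Theorem~\ref{thm:multi} applies to these lotteries. The sets that it returns lie under them, and so have the required properties.
\end{proof}

\begin{lemma}\label{lem:stranded}
The stranded agents can be given sets $(T_k)$ of multiplicity at most $7$ such that $v_k(T_k)\ge z/6$ and $T_k\cap(H_k\cup Q)=\emptyset$.
\end{lemma}

\begin{proof}
Fix a stranded agent $k$. Let $O_k$ consist of $T\cap Z_k$ and of the items taken by agents before $k$. Since $k$ is critical and took nothing, $H_k\subseteq O_k$. Let $q_k=1-b_k|O_k|$. Since $k$ is rich, $q_k<1/8$.

We next bound $q_k$ from below. An agent $i<k$ who took an item contributes $b_k\le b_i$ to $b_k|O_k|$. A poor agent $i<k$ contributes at most $b_k|T_i\cap Z_k|\le b_i$. A poor agent $i>k$ contributes nothing, since $T_i$ avoids $Z_i\supseteq Z_k$. Hence $q_k$ is at least the total entitlement of all agents other than the earlier takers and the earlier poor agents. In particular,
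\begin{equation}\label{eq:q}
q_k\ge\sum_{i\text{ stranded}}b_i>0\qquad\text{and}\qquad q_k\ge\sum_{i>k}b_i\ge(i^*-k)b_{i^*}.
\end{equation}
By \eqref{eq:critical} and \eqref{eq:q}, $kb_{i^*}>7/16-1/8>1/4$. As $kb_k\le1$, this gives $b_{i^*}>b_k/4$. Therefore
\[
|Q\setminus O_k|\le i^*-k\le4q_k/b_k.
\]

Draw $S\sim\D_k$. We have $\Pr[S\cap O_k=\emptyset]\ge q_k$ and $\Ex|S\cap(Q\setminus O_k)|\le4q_k$. So with probability at least $q_k/2$, the set $S$ avoids $O_k$ and has fewer than $8$ items in $Q$. Condition on this event and delete the items of $Q$. The remaining value is at least $1-8\gamma\ge1/2$.

Lemma~\ref{lem:split} gives a $(z,2b_k/(Kq_k))$-lottery. By \eqref{eq:q}, these marginal bounds sum to at most $2/K\le2^{-9}$ over the stranded agents. Theorem~\ref{thm:multi} completes the proof.
\end{proof}

The last lemma establishes Theorem~\ref{thm:main}.

\begin{lemma}\label{lem:final}
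Algorithm~\ref{alg} returns disjoint sets, and every agent receives value at least $\gamma$.
\end{lemma}

\begin{proof}
\textbf{Disjointness.}
The sets of the poor and stranded agents avoid $Q$. So do the two items reserved by a paired agent $i$. Indeed, if $i>i^*$, they lie outside $Z_{i^*}\supseteq Q$. If $i\le i^*$, no earlier agent took them, since they lie outside $Z_{i-1}$. As $i$ herself took nothing, both belong to $T$, which avoids $Q$.

The sets of the poor and stranded agents have multiplicity at most $14$, so four applications of Lemma~\ref{lem:halve} make them disjoint. The reserved pairs are disjoint from one another. Adding them gives multiplicity at most $2$, and the last application removes all overlaps.

\smallskip\noindent\textbf{Value.}
An agent who took an item has value at least $\gamma$. A paired agent holds two large items. Lemma~\ref{lem:halve} leaves her positive value, and hence at least one of them.

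A poor or stranded agent holds no large item. If her value is $x$ before an application of Lemma~\ref{lem:halve} and $x'$ after it, then $x'\ge(x-\gamma)/2$, that is, $x'+\gamma\ge(x+\gamma)/2$. After five applications, her value is at least
\[
\frac z{6\cdot32}-\gamma\ge2^{-24}-2^{-25}=\gamma.\qedhere
\]
\end{proof}

\appendix
\section{Proofs deferred from the preliminaries}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:halve}]
We follow Feige's argument. Consider the game in which two players alternately take items from a set $A$ until none remain. We claim that the first player can secure value $v(A)/2$. If not, the second player has a strategy that keeps her below this value. By subadditivity, that strategy gives the second player a set of value more than $v(A)/2$. An extra move never hurts when $v$ is monotone, so the first player can steal this strategy, a contradiction. For the same reason, she can secure $v(A)/2$ even if her opponent sometimes passes.

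For each item, pair up the agents who hold it, adding a dummy agent if their number is odd. Each pair becomes an edge, labelled by the item, of a multigraph on the agents. The edges at agent $i$ correspond to the items of $A_i$. Awarding every edge to one endpoint leaves multiplicity at most $\lceil d/2\rceil$.

We award the edges using a token. Its holder takes one of her remaining edges and passes the token to the other endpoint. If she has no remaining edge, the token goes to any agent who has one. An agent thus receives the token whenever she loses an edge. So she loses at most one edge before her first turn, and at most one between consecutive turns. She can therefore play as the first player on $A_i$, or on $A_i-e$ for some $e$, against an opponent who may pass.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:median}]
List $\Theta$ in the order $o$ as $\theta_1,\theta_2,\dots$, and let $\theta_j=\theta^o(u)$, so that $\mu(\theta_j)>0$. For $i\le j$, moving $\theta_j$ to position $i$ does not increase the objective. Hence
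\[
0\le\sum_{i\le g<j}\mu(\theta_g)\bigl(B(\theta_g,\theta_j)-B(\theta_j,\theta_g)\bigr)
\le\sum_{i\le g<j}\mu(\theta_g)\bigl(2B(\theta_g,\theta_j)-1\bigr).
\]
We also have $B(\theta_j,\theta_j)\ge1/2$. So the piecewise linear function
\[
z\mapsto\int_z^u\bigl(B(\theta^o(y),\theta_j)-\tfrac12\bigr)\,dy
\]
is nonnegative at $0$, at $u$, and at each of its breakpoints in between. It is therefore nonnegative on $[0,u]$.
\end{proof}

\end{document}
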